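\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\ii}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\BB}{\mathcal{B}}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\mult}{mult}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\title{The Hilbert Function of a Curve on a\\ Rationally Connected Variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth rationally connected projective variety of dimension $n \geq 3$, with hyperplane class $H$. We prove a maximal rank theorem for curves of large degree on $X$. For $(\beta, g)$ in the interior of the Brill--Noether range of $X$, a general curve of genus $g$ has an embedding of class $\beta$ with the expected Hilbert function, provided that
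\[(Y \cdot \beta)\, H^n < n\, (Y \cdot H^{n-1})(H \cdot \beta)\]
for every nonzero pseudoeffective divisor class $Y$. Conversely, if the inequality is reversed for some $Y$, then no smooth curve of this class and genus has the expected Hilbert function. The inequality is automatic on Fano manifolds of Picard rank one and on rational homogeneous spaces.
\end{abstract}

\section{Introduction}

Let $X \subseteq \pp^r$ be a smooth variety of dimension $n \geq 3$, with hyperplane class $H$. How many hypersurfaces of each degree contain a general curve $C \subset X$ of given class and genus? One expects that $C$ has \emph{maximal rank}, meaning that each restriction map
\[H^0(\oo_X(k)) \to H^0(\oo_C(k))\]
is injective or surjective. For $X = \pp^n$ and curves with general moduli, this is the Maximal Rank Conjecture. It was proved for rational space curves by Hirschowitz \cite{hir}, for nonspecial curves by Ballico and Ellia \cite{be}, and in general by Larson \cite{mrc}; for disconnected curves see \cite{hh,ballico}. Those proofs move part of the curve into a hyperplane or a quadric. They therefore need to control the section of the rest of the curve by that hypersurface, which is the subject of Larson's paper \cite{section}.

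For other targets, the existence of curves with general moduli and the variation of their hypersurface sections have been studied in a number of cases \cite{cl,lian,ran}. The method just described does not carry over to an arbitrary target, whose hyperplane sections need not contain any free curves. In this paper we use a different method to answer the question, in large degree, on every rationally connected variety. The expectation above turns out to be false in general, and the only obstruction comes from sections of the curve by divisors.

\medskip

\noindent
We first describe the range of classes and genera to be considered.

\begin{defi}
A map $f \colon C \to X$ from a smooth curve is \emph{$j$-free} if $H^1(f^* T_X(-D)) = 0$ for every effective divisor $D$ of degree $j$. We call $f$ \emph{free} if it is $1$-free, and a \emph{BN-curve} if it is $0$-free. Its \emph{type} is the lattice point $(f_*[C], g(C)) \in N_1(X)_\zz \times \zz$. We write $\BB$ for the convex cone generated by the types of free maps, and $\BB^\circ$ for its interior relative to the half-space $N_1(X)_\rr \times \rr_{\geq 0}$.
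\end{defi}

A BN-curve deforms along with every deformation of its source, so its general deformation has general moduli. When $X$ is rationally connected, $\BB^\circ$ contains points with $g = 0$, and the type of \emph{every} BN-curve lies within bounded distance of $\BB$ (see Section~\ref{sec:free}). Thus $\BB$ is the asymptotic Brill--Noether range of $X$. For instance, on $\pp^n$ the set $\BB^\circ$ is given by $0 \leq g < \frac{n+1}{n} d$.

Now let $C$ have class $\beta$, large degree $d = H \cdot \beta$, and genus $O(d)$. The restriction map is expected to become surjective when $k^{n-1} H^n \approx n! \cdot d$. The $Y \cdot \beta$ points in which $C$ meets a divisor $Y$ must then impose independent conditions on $H^0(\oo_Y(k))$, whose dimension is about $n d\, (Y \cdot H^{n-1}) / H^n$. This suggests the following condition.

\begin{defi}
A curve class $\beta$ is \emph{admissible} for an ample $\rr$-divisor class $A$ if
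\begin{equation} \label{adm}
(Y \cdot \beta)\, A^n < n\, (Y \cdot A^{n-1})(A \cdot \beta)
\end{equation}
for every nonzero pseudoeffective divisor class $Y$.
\end{defi}

\begin{thm} \label{main}
Let $X \subseteq \pp^r$ be a smooth rationally connected variety of dimension $n \geq 3$. Let $\Omega \subset \BB^\circ$ be a compact set of pairs $(\beta, g)$ with $\beta$ admissible for $H$. Then all but finitely many lattice points $(\beta, g)$ of the cone $\rr_{>0} \cdot \Omega$ are types of smooth BN-curves $C \subset X$ of maximal rank.

In particular, for these types, a general curve of genus $g$ has an embedding in $X$ of class $\beta$ and of maximal rank.
\end{thm}

\begin{thm} \label{converse}
Let $X$ be as above. Let $\Omega \subset \BB^\circ$ be a compact set of pairs $(\beta, g)$ for each of which the strict opposite of \eqref{adm} holds, with $A = H$, for some pseudoeffective $Y$. Then only finitely many lattice points of $\rr_{>0} \cdot \Omega$ are types of smooth curves $C \subset X$ of maximal rank.
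\end{thm}

\begin{cor} \label{fano}
If every effective divisor on $X$ is nef, then the conclusion of Theorem~\ref{main} holds for every compact set $\Omega \subset \BB^\circ$. This applies to all Fano manifolds of Picard rank one, and to all rational homogeneous spaces, of dimension at least three.
\end{cor}

For example, let $X \subset \pp^8$ be the blowup of $\pp^3$ at a point $p$, embedded by the quadrics through $p$. Consider rational curves of degree $a$ with multiplicity $b$ at $p$, where $a \to \infty$ and $b/a \to t \in (0,1)$. Applied to the exceptional divisor, \eqref{adm} reads $7b < 3(2a - b)$. Curves of maximal rank therefore exist if $t < 3/5$, and do not exist if $t > 3/5$.

Our bounds on the degree are not effective, and we do not treat the boundary of $\BB$ (apart from the face $g = 0$) or the boundary of the admissible region. If the BN-curves of a given type form several components, Theorem~\ref{main} concerns one of them.

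\medskip

The proof degenerates $X$ to the union of its blowup at a point and a copy of $\pp^n$. The curve degenerates to a rational curve in $\pp^n$, attached to many disjoint curves of bounded degree on the blowup. We can arrange that the rational curve contributes nothing to cohomology. For this we use the genus zero case of the Maximal Rank Conjecture, which is the only case that we assume.

In Section~\ref{sec:free} we construct the curves of bounded degree. In Section~\ref{sec:nef} we show that general curves, taken with multiplicities, impose independent conditions almost up to the numerical limit; this is where admissibility is needed. Section~\ref{sec:local} compares the conditions imposed on a linear system by a multiple curve and by several disjoint curves. A multiple curve imposes fewer conditions in total, but at least as many of them fail to be independent. In Section~\ref{sec:approx} we turn this into an inequality valid for every linear subsystem, and deduce maximal rank in degree $k$ up to an error $O(k^2)$. Section~\ref{sec:exact} removes the error, and Section~\ref{sec:connect} joins the curves together to prove Theorem~\ref{main}. Theorem~\ref{converse} is proved in Section~\ref{sec:converse}.

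Several of our tools come from elsewhere. Lemma~\ref{stationary} is the stationarity argument of \AA dlandsvik \cite{adl} and Nenashev \cite{nen}, as developed by Blomenhofer and Casarotti \cite{bc}; our Proposition~\ref{stable} replaces their assumption of an irreducible group action. Differentiating sections with respect to parameters is a technique of Ein, K\"uchle and Lazarsfeld \cite{ekl}, and Lemma~\ref{web} follows the classical bound on the rank of a web. Embedded points created by colliding curves were used by Hartshorne and Hirschowitz \cite{hh}. The degeneration of $X$ is the one used for plane linear systems by Ciliberto and Miranda \cite{cm}, following Ran.

\subsection*{Conventions}

\begin{itemize}
\item We work over $\cc$. Varieties are projective, and smooth curves are connected.
\item Divisor classes and their pullbacks to blowups are denoted by the same letter.
\item Distances in $N_1(X)_\rr \times \rr$ are measured by the maximum norm, in a fixed basis of $N_1(X)_\zz$.
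\end{itemize}

\section{Free Curves \label{sec:free}}

In this section $X$ is rationally connected. Through every point of $X$ there is then a map from $\pp^1$ on which $T_X$ splits with all summands of degree at least $4$ \cite[IV.3.9]{kol}. The deformations of such a map sweep out an open set. So finitely many classes of such maps suffice to cover $X$, and a single class suffices on a dense open set $X^\circ$.

\begin{lm} \label{teeth}
If $f \colon C \to X$ is a BN-curve of type $(\beta, g)$, then there is a $3$-free embedded curve of type $(\beta + \gamma, g)$, where $\gamma$ lies in a finite set depending only on $X$. If $f(C)$ meets $X^\circ$, we may take $\gamma$ to be a fixed class $\gamma_0$.
\end{lm}

\begin{proof}
For $D \in \sym^3 C$ we have $h^1(f^* T_X(-D)) \leq 3n$, so twisting up by $3n$ general points kills this group. Each such twist thus lowers the dimension of the locus of $D$ where the group is nonzero. Hence, if $P$ consists of $12n$ general points, then $H^1(f^* T_X(P - D)) = 0$ for all effective $D$ of degree at most $3$.

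Attach rational curves $R_i$ as above at the points of $P$. On the resulting comb $C_0$ we have $H^1(T_X) = 0$, so the map extends to a one-parameter smoothing of $C_0$ with smooth total space. Let $\mathcal{E}$ be the pullback of $T_X$ to the total space, twisted by $\sum R_i$. It restricts to $f^* T_X(P)$ on $C$, and has summands of degree at least $3$ on each $R_i$. For any subscheme $Z \subset C_0$ of length $3$ there is an exact sequence
\[0 \to (\ii_Z \cap \ii_C) \otimes \mathcal{E} \to \ii_Z \otimes \mathcal{E} \to f^* T_X(P - Z \cap C) \to 0.\]
Here $\ii_Z \cap \ii_C$ has colength at most $3$ in $\bigoplus \oo_{R_i}(-1)$, so both outer terms have vanishing $H^1$. By semicontinuity and properness of the relative Hilbert scheme of points, the nearby maps are $3$-free. As $n \geq 3$, their general deformations are embeddings \cite[II.1.8]{kol}.
\end{proof}

\begin{lm} \label{types}
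Let $\bar{v} \in \BB^\circ$. There is $\delta > 0$ with the following property. If $v \in N_1(X)_\zz \times \zz_{\geq 0}$ satisfies $|\sigma v - \bar{v}| \leq \delta$ for some $0 < \sigma \leq \delta$, then $v$ is the type of a $3$-free embedded curve.
\end{lm}

\begin{proof}
Any finite collection of free maps can be moved through a general point of $X$ and attached there to a contracted $\pp^1$. On the resulting nodal curve $H^1(T_X) = 0$, so it smooths to a BN-curve meeting $X^\circ$. By Lemma~\ref{teeth}, it suffices to write $v - (\gamma_0, 0)$ as a sum of types of free maps.

The Chow group of $1$-cycles on $X$ is generated by rational curves \cite[Theorem~1.3]{tz}. Every rational curve becomes free after attaching free rational curves and smoothing \cite[II.7.9, II.7.10]{kol}. So the classes of free rational curves generate $N_1(X)_\zz$. A double cover of a $2$-free rational curve gives a free map of some type $(\beta_1, 1)$, and thus the free types generate the whole lattice.

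Recall that if finitely many vectors generate a lattice as a group, then the semigroup they generate contains all lattice points in a translate of their cone. Write $\bar{v} = (\bar{\beta}, \bar{g})$. If $\bar{g} > 0$, then $\bar{v}$ is interior to a cone spanned by finitely many free types that generate the lattice, and we are done. If $\bar{g} = 0$, then $\bar{\beta}$ is interior to a cone spanned by finitely many free rational classes that generate $N_1(X)_\zz$. We write
\[v - (\gamma_0, 0) = g \cdot (\beta_1, 1) + (\beta', 0).\]
Since $|\sigma \beta' - \bar{\beta}| = O(\delta)$, the class $\beta'$ is a sum of free rational classes when $\delta$ is small.
\end{proof}

\section{Nef Divisors on Blowups \label{sec:nef}}

In Sections~\ref{sec:nef}--\ref{sec:exact}, $X$ is any smooth variety of dimension $n \geq 3$. The results will be applied to a blowup of the variety in Theorem~\ref{main}.

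\begin{defi}
A \emph{family} $\RR$ is an irreducible open subset of the Hilbert scheme of $X$ whose members are smooth $2$-free curves.
\end{defi}

Let $R$ be a member of a family $\RR$, with normal bundle $N$. Then $\RR$ is smooth at $R$, and $H^0(N) \to N|_D$ is surjective for every effective $D$ of degree $2$. In particular $\deg N > 0$, and the universal curve is smooth over $X$. So a general member is not contained in a given divisor, and is disjoint from a given closed set of codimension at least $2$.

We write $\mu R$ for the subscheme defined by $\ii_R^\mu$. Its structure sheaf is filtered by the bundles $\sym^j N^\vee$ for $j < \mu$. Therefore, for any line bundle $\LL$ on $X$,
\begin{equation} \label{chi}
\chi(\LL|_{\mu R}) = M(\mu) \cdot \chi(\LL|_R) - \ell(\mu),
\end{equation}
where
\[M(\mu) = \binom{\mu + n - 2}{n - 1} \quad \text{and} \quad \ell(\mu) = M(\mu) \cdot \frac{(\mu - 1) \deg N}{n}.\]
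Since $N^\vee$ is a subsheaf of $\oo_R^{n-1}$, we also have
\begin{equation} \label{h0}
h^0(\LL|_{\mu R}) \leq M(\mu) \cdot h^0(\LL|_R).
\end{equation}

\begin{defi}
For an ample $\rr$-divisor class $A$, let $c(A, R)$ be the largest number $c$ such that
\[n c\, (A \cdot R) \leq A^n \quad \text{and} \quad c\, (Y \cdot R) \leq Y \cdot A^{n-1} \ \text{ for all effective divisors } Y.\]
\end{defi}

Because the pseudoeffective cone has a compact slice, $c(A, R)$ is positive and continuous in $A$.

\begin{prop} \label{nef}
Let $0 < c < c(A, R)$. There is $t_0 > 0$ such that, for every $s$ and all $t_1, \ldots, t_s \in (0, t_0]$ with $\sum t_i^{n-1} \leq c$, the class $A - \sum t_i E_i$ is nef on the blowup of $X$ along $s$ very general members $R_1, \ldots, R_s$ of $\RR$.
\end{prop}

\begin{proof}
Choose an ample $\mathbb{Q}$-divisor $A'$ with $A - A'$ ample and $c < c(A', R)$. Then choose $t_0$ so that $A - A' - 2t_0 E$ is ample on the blowup along a general member of $\RR$. We take $(R_1, \ldots, R_s)$ to be generic over a countable field of definition of these data. Each $R_i$ is then general with respect to every subvariety constructed from the others.

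Suppose an irreducible curve $\Gamma$ has negative degree. Since $A - t_i E_i$ is nef, $\Gamma$ lies in no $E_i$. It is therefore the proper transform of a curve in $X$, also denoted $\Gamma$, which meets one of the $R_i$, say $R_1$. By the choice of $t_0$, for every set of indices $I$ with $1 \in I$ and $\# I \leq 2$,
\begin{equation} \label{neg}
\Big(A' - \sum_{j \notin I} t_j E_j\Big) \cdot \Gamma < 0.
\end{equation}
Let $B_I \subseteq X$ be the common zero locus of all sections of $lA'$, for $l$ sufficiently divisible, that vanish to order $\lceil l t_j \rceil$ along $R_j$ for every $j \notin I$. By \eqref{h0}, the number of conditions is at most $(c\,(A' \cdot R) + o(1))\, l^n / (n-1)!$. This is less than $h^0(lA')$ for large $l$, so $B_I \neq X$. By \eqref{neg}, $\Gamma \subseteq B_I$.

The set $B_{\{1\}}$ does not depend on $R_1$. So each of its points on $R_1$ lies on a single component, and that component is a divisor. Hence $\Gamma$ lies in a unique component $Y$ of $B_{\{1\}}$, and $Y$ is a divisor. For $i \neq 1$, the same reasoning shows that $\Gamma$ lies in a divisorial component of $B_{\{1, i\}} \subseteq B_{\{1\}}$, which must be $Y$. As $B_{\{1,i\}}$ does not depend on $R_i$, we conclude that $Y$ does not contain $R_i$.

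We now repeat the count on $Y$. For $j \neq 1$, each quotient $\ii_{R_j}^i \oo_Y / \ii_{R_j}^{i+1} \oo_Y$ is a quotient of $\sym^i N^\vee \otimes \oo_{Y \cap R_j}$. So $\oo_Y / \ii_{R_j}^\mu \oo_Y$ has length at most $M(\mu)(Y \cdot R)$. Since $c\,(Y \cdot R) < Y \cdot A'^{\,n-1}$, for large $l$ there are nonzero sections of $lA'|_Y$ lying in $\ii_{R_j}^{\lceil l t_j \rceil} \oo_Y$ for all $j \neq 1$. By \eqref{neg}, they all vanish on $\Gamma$. Their common zero locus has codimension at least $2$ in $X$ and does not depend on $R_1$. It is therefore disjoint from $R_1$, although it contains $\Gamma$. This is a contradiction.
\end{proof}

If $A - \sum t_i E_i$ is nef, it remains nef when the $t_i \geq 0$ are decreased, as one checks separately on curves inside and outside the $E_i$. We will use nefness through the Kawamata--Viehweg vanishing theorem \cite[4.3.1 and 4.3.16]{laz}. The blowup along disjoint smooth curves $R_i$ has canonical class $K_X + (n-2) \sum E_i$, so
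\begin{equation} \label{kv}
\LL - K_X - \sum (\mu_i + n - 2) E_i \ \text{ nef and big} \quad \Longrightarrow \quad H^1\Big(\LL \otimes \prod \ii_{R_i}^{\mu_i}\Big) = 0.
\end{equation}
The conclusion is an open condition on the tuple $(R_i)$.

\section{Linear Systems Along a General Curve \label{sec:local}}

Fix a family $\RR$, a line bundle $\LL$, and a subspace $K \subseteq H^0(\LL)$. Throughout this section, $R$ is a member of $\RR$ that is general with respect to $K$. Let $K_j \subseteq K$ consist of the sections vanishing to order $j$ along $R$, and let
\[G_j = K_j / K_{j+1} \subseteq H^0(\sym^j N^\vee \otimes \LL)\]
be the space of their leading terms. We write $\rk(K) = \dim G_0$ for the rank of $K \to H^0(\LL|_R)$.

\begin{lm} \label{contract}
Contraction with any $v \in H^0(N)$ maps $G_{j+1}$ into $G_j$.
\end{lm}

\begin{proof}
Since $R$ is general, any $F \in K_{j+1}$ extends to a family $F_t \in K$ vanishing to order $j+1$ along $R_t$, where $R_t$ is an arc in $\RR$ with tangent vector $v$. In local coordinates $(z, y)$ with $R = \{y = 0\}$, the curve $R_t$ is given by $y = t v(z) + O(t^2)$. Thus $\frac{d}{dt} F_t|_{t=0} \in K$ vanishes to order $j$ along $R$. Its leading term is minus the derivative of the leading term of $F$ in the direction $v$.
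\end{proof}

\begin{lm} \label{small}
We have $\dim K \leq \rk(K)^n$.
\end{lm}

\begin{proof}
Assume $K \neq 0$, and let $\nu$ be the largest order of vanishing of a nonzero element of $K$ at a general point $p \in X$. Then $\dim K \leq \binom{\nu + n}{n} \leq (\nu + 1)^n$. Differentiating with respect to $p$, as in Lemma~\ref{contract}, shows that all of the orders $0, 1, \ldots, \nu$ occur. A member of $\RR$ passes through $p$ with a general tangent direction, and the same orders occur after restricting to it. So $\rk(K) \geq \nu + 1$.
\end{proof}

The next lemma says that multiples of a general hyperplane section of a curve impose independent conditions on every sufficiently large linear system.

\begin{lm} \label{web}
Let $U$ be a very ample linear system of degree $e$ on $R$, and let $G \subseteq H^0(\LL|_R)$ be a subspace with $\dim G > (j + e)e$. Then $G \to H^0(\LL|_{j\Delta})$ is surjective for a general divisor $\Delta$ of $U$.
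\end{lm}

\begin{proof}
Suppose not, and take $j \geq 1$ minimal. For sections $u \in U$ near a general section $u_0$, let $x_1(u), \ldots, x_e(u)$ be the zeros of $u$. In local coordinates there is a relation
\begin{equation} \label{relation}
\sum_{p = 1}^e \sum_{i < j} c_{p,i}(u) \, F^{(i)}(x_p(u)) = 0 \quad \text{for all } F \in G,
\end{equation}
with holomorphic coefficients. By minimality, some $c_{p, j-1}$ is nonzero. Monodromy permutes the $x_p$ transitively, so by taking a general relation we may assume that $c_{p,j-1}(u_0) \neq 0$ for every $p$.

Suppose $F \in G$ vanishes to order $j - 1 + l$ at every $x_p(u_0)$. The term of degree $l$ in the Taylor expansion of \eqref{relation} at $u_0$ gives
\[\sum_p c_{p,j-1}(u_0) \, F^{(j-1+l)}(x_p(u_0)) \, (dx_p)^l = 0.\]
The linear form $dx_p$ on $U$ is a nonzero multiple of evaluation at $x_p$. These $e$ forms are pairwise nonproportional, so their $l$th powers are independent for $l \geq e - 1$. For such $l$, the section $F$ must vanish to order $j + l$ at every $x_p(u_0)$. By induction, an element of $G$ vanishing on $(j + e - 2)\Delta$ is zero. Hence $\dim G \leq (j + e - 2)e$, a contradiction.
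\end{proof}

\begin{lm} \label{corank}
Let $e = \deg N$. Suppose that $H^1(\LL|_R) = 0$ and $\rk(K) > (\nu + e)e$. Then the cokernel of $K \to H^0(\LL|_{\nu R})$ has dimension at least
\[M(\nu) \cdot \big(h^0(\LL|_R) - \rk(K)\big).\]
\end{lm}

\begin{proof}
Choose general sections $v_1, \ldots, v_{n-1}$ of $N$, spanning a subspace $V$. The last $n - 2$ of them span a trivial subbundle with quotient $\det N$, and the image of $H^0(N)$ in $H^0(\det N)$ is very ample. The divisor $\Delta$ of $v_1 \wedge \cdots \wedge v_{n-1}$ is a general divisor of this linear system. By Lemma~\ref{web}, $G_0$ surjects onto $H^0(\LL|_{j\Delta})$ for all $j \leq \nu$. Consequently
\begin{equation} \label{complement}
G_0 + H^0(\LL|_R(-j\Delta)) = H^0(\LL|_R) \quad \text{and} \quad H^1(\LL|_R(-j\Delta)) = 0.
\end{equation}
By Cramer's rule,
\[\sym^j V^\vee \otimes \oo_R(-j\Delta) \subseteq \sym^j N^\vee \subseteq \sym^j V^\vee \otimes \oo_R.\]
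So \eqref{complement} shows that $H^1(\sym^j N^\vee \otimes \LL) = 0$, and that
\[H^0(\sym^j N^\vee \otimes \LL) \to \sym^j V^\vee \otimes \big(H^0(\LL|_R) / G_0\big)\]
is surjective. This map kills $G_j$, by Lemma~\ref{contract} applied $j$ times. The dimension of the cokernel in question is the sum of the codimensions of the $G_j$ for $j < \nu$, and the bound follows.
\end{proof}

Our last lemma goes in the other direction. When $K$ is large enough, a multiple rational curve can be traded for disjoint ones, even though these impose more conditions.

\begin{lm} \label{separate}
Suppose the members of $\RR$ are rational. Let $\mu \geq 2$, and put $\ell = \ell(\mu)$ and $j_1 = \mu + \ell + \ell^2$. Assume that:
\begin{enumerate}
\item $H^1(\LL|_{\mu R}) = 0$, and $K \to H^0(\LL|_{\mu R})$ is surjective.
\item For some $\nu$, we have $K_\nu = 0$ and $\dim K > j_1 \nu^{n-2} h^0(\LL|_R)$.
\end{enumerate}
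Then $K \to H^0(\LL|_S)$ is surjective for a general union $S$ of $M(\mu)$ members of $\RR$.
\end{lm}

\begin{proof}
We first show that $G_{j_1}$ generates $\sym^{j_1} N^\vee \otimes \LL$ on a dense open set $R^\circ \subseteq R$. By Lemma~\ref{contract}, the annihilators of the $G_j$ at the generic point of $R$ form an ideal in a polynomial ring in $n - 1$ variables. If this ideal contained a nonzero form of degree $j_1$, then every $G_j$ would generate a sheaf of rank at most $j_1 (j+1)^{n-3}$. Now $\sym^j N^\vee$ embeds in a trivial bundle, so a subsheaf of $\sym^j N^\vee \otimes \LL$ of rank $i$ embeds in $(\LL|_R)^{\oplus i}$. We would obtain
\[\dim K = \sum_{j < \nu} \dim G_j \leq j_1 \nu^{n-2} h^0(\LL|_R),\]
contrary to assumption.

Let $P \subset R^\circ$ be a set of at most $\ell$ points, and let $j < \mu + \ell$. Since $N$ is ample on $R \simeq \pp^1$ and $j_1 - j > \ell^2$, the space $\sym^{j_1 - j} H^0(N)$ surjects onto $(\sym^{j_1 - j} N)|_{\ell P}$. Contracting with $G_{j_1}$, and using Lemma~\ref{contract}, we see that
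\begin{equation} \label{jets}
G_j \to (\sym^j N^\vee \otimes \LL)|_{\ell P} \quad \text{is surjective.}
\end{equation}

Next we construct a limit of $S$. Choose $M(\mu)$ general sections $v_\alpha \in H^0(N)$. Call $x \in R$ \emph{good} if no nonzero polynomial of degree less than $\mu$ on the vector space $N_x$ vanishes at all the $v_\alpha(x)$. The space of such polynomials has dimension $M(\mu)$, and $N$ is globally generated. So all but finitely many points are good, including every point of $R \smallsetminus R^\circ$. Choose arcs $R_\alpha(t)$ in $\RR$ through $R$ with tangent vectors $v_\alpha$. The differences of the $v_\alpha$ vanish nowhere, so these curves are disjoint for small $t \neq 0$. Let $S_0$ be the flat limit of their union.

Near a good point, write $R_\alpha(t)$ as $y = t v_\alpha(z, t)$. The local ring of the total space of the family is the subring of $\cc\{z, t\}^{M(\mu)}$ spanned over $\cc\{z,t\}$ by the elements $y^\gamma = t^{|\gamma|} (v_\alpha^\gamma)_\alpha$, where $\gamma$ is a multi-index. The vectors $(v_\alpha^\gamma)_\alpha$ with $|\gamma| < \mu$ form a basis of $\cc\{z, t\}^{M(\mu)}$. Hence the subring is free on the $y^\gamma$ with $|\gamma| < \mu$, and all other $y^\gamma$ are divisible by $t$ in it. Thus $S_0$ agrees with $\mu R$ near every good point.

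Since $\mu R$ has no embedded points, $\mu R \subseteq S_0$. The quotient $Q = \ii_R^\mu / \ii_{S_0}$ has length $\ell$ by \eqref{chi}, and is supported on a set $P \subset R^\circ$. Filter $Q$ by the images of the $\ii_R^j$. The graded pieces vanish for $j \geq \mu + \ell$, and the others are quotients of $(\sym^j N^\vee)|_{\ell P}$. By \eqref{jets}, $K_\mu$ surjects onto $Q \otimes \LL$. Together with the first assumption, this shows that $K$ surjects onto $H^0(\LL|_{S_0})$ and that $H^1(\LL|_{S_0}) = 0$. The lemma follows by semicontinuity.
\end{proof}

\section{Approximate Maximal Rank \label{sec:approx}}

For this section and the next, we fix the following data:
\begin{itemize}
\item An ample $\rr$-divisor class $A$ on $X$.
\item Families $\RR_1, \ldots, \RR_u$ whose classes are admissible for $A$.
\item A family $\RR_0$ of rational curves, whose class need not be admissible.
\item Line bundles $\LL = \LL_k$, for $k$ in a sequence tending to infinity, with $\LL_k / k \to A$ numerically.
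\end{itemize}
Put $W = H^0(\LL)$, and let $W_Z \subseteq W$ be the space of sections vanishing on a subscheme $Z$. Write $a_\tau = h^0(\LL|_R)$ for $R \in \RR_\tau$, and $\rk_\tau(K)$ for the rank of $K$ on a general member of $\RR_\tau$. By Kodaira vanishing and Riemann--Roch,
\[\dim W \sim k^n A^n / n! \quad \text{and} \quad a_\tau \sim k \, (A \cdot R).\]

By a \emph{ribbon} we mean the double structure on a member $R$ of $\RR_0$ defined by a line subbundle $\oo_{\pp^1}(1) \subset N$. Since $N(-1)$ is globally generated of rank at least $2$, ribbons exist and form an irreducible family. On a ribbon, $\chi(\LL) = 2a_0 - 1$.

\begin{defi}
Let $R_1, R_2, \ldots$ be a general tuple of members of $\RR_0$. Let $Z$ be a union of schemes $Z_i$, each of which is either $\mu_i R_i$ or a ribbon on $R_i$; in the latter case put $\mu_i = 2$. The \emph{weight} of $Z$ is $\sum (\mu_i + n - 2)^{n-1}$.
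\end{defi}

\begin{prop} \label{stable}
There are $\theta, \eta > 0$, depending only on $A$ and the families, such that the following holds for $k \gg 0$ and every $Z$ of weight at most $(\theta k)^{n-1}$.
\begin{enumerate}
\item The map $W \to H^0(\LL|_Z)$ is surjective, $H^1(\LL|_Z) = 0$, and $\dim W_Z \geq \frac{1}{2} \dim W$.
\item If $K \subseteq W_Z$ is any subspace and $\varphi = \dim K / \dim W_Z$, then for $1 \leq \tau \leq u$,
\begin{equation} \label{stability}
\rk_\tau(K) \geq a_\tau \varphi \big(1 + \eta (1 - \varphi)\big).
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
We may treat one $\tau$ at a time. For small $\theta$, the bound on $\dim W_Z$ follows from \eqref{h0}, and the groups $H^1(\sym^j N^\vee \otimes \LL)$ vanish on members of $\RR_0$ for $j \leq \theta k$. This gives the last two claims of (1).

By Lemma~\ref{small}, $\rk_\tau(K) \geq c_1 \varphi^{1/n} a_\tau$ for a constant $c_1 > 0$. So there is $\varphi_0 > 0$ such that \eqref{stability} holds whenever $\varphi \leq \varphi_0$ and $\eta \leq 1$. We may thus assume $\varphi \geq \varphi_0$. Then $\rk_\tau(K)$ is at least a fixed multiple of $k$. Hence there is $t_* > 0$, independent of $K$ and $Z$, such that Lemma~\ref{corank} applies for all $\nu \leq t_* k$.

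\smallskip

\emph{Step 1.} We find finitely many disjoint members of $\RR_\tau$, and numbers $t_i \in (0, t_*]$, such that $A - \sum t_i E_i$ is nef on their blowup and
\begin{equation} \label{gain}
\sum t_i^{n-1} > \frac{A^n}{n (A \cdot R)}.
\end{equation}
Blow up one member $R$. For small $t_1 > 0$, the class $\hat{A} = A - t_1 E_1$ is ample, and
\[\hat{A}^n = A^n - n t_1^{n-1} (A \cdot R) + t_1^n \deg N.\]
If $\hat{Y}$ is the proper transform of a prime divisor $Y$, then
\[\hat{Y} \cdot \hat{A}^{n-1} = Y \cdot A^{n-1} - t_1^{n-1} (Y \cdot R) - \mult_R(Y) \, (E_1 \cdot \hat{A}^{n-1}).\]
Both $Y \cdot R$ and $\mult_R(Y)$ are bounded by a fixed multiple of $Y \cdot A^{n-1}$, and $E_1 \cdot \hat{A}^{n-1} = O(t_1^{n-2})$. So $\hat{Y} \cdot \hat{A}^{n-1} \geq (1 - O(t_1))\, Y \cdot A^{n-1}$, uniformly in $Y$.

The members $R'$ of $\RR_\tau$ disjoint from $R$ form a family on the blowup, with $\hat{Y} \cdot R' = Y \cdot R$ and $E_1 \cdot R' = 0$. By compactness, the ratio of the two sides of \eqref{adm} is bounded away from $1$. For small $t_1$, we therefore have
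\[c(\hat{A}, R') = \frac{\hat{A}^n}{n (A \cdot R)} > \frac{A^n}{n (A \cdot R)} - t_1^{n-1},\]
where the inequality uses $\deg N > 0$. Proposition~\ref{nef}, applied to $\hat{A}$, now supplies the remaining curves and the numbers $t_2, t_3, \ldots$.

\smallskip

\emph{Step 2.} Choose $\epsilon > 0$ so that \eqref{gain} still holds for the numbers $(1 - 2\epsilon) t_i$. Put
\[\nu_i = \lfloor (1 - 2\epsilon) t_i k \rfloor - (n - 2).\]
Then there is $\eta \in (0, 1)$ such that, for $k \gg 0$,
\begin{equation} \label{many}
(1 - \eta) \sum M(\nu_i) \geq \frac{\dim W}{a_\tau}.
\end{equation}
Let $E_i'$ be the exceptional divisors over the curves supporting $Z$, which for the moment we take to be very general. If $\theta$ is small, Proposition~\ref{nef} for $\epsilon A$ and $\RR_0$ shows that $\epsilon k A - \sum (\mu_i + n - 2) E_i'$ is nef. The class $(1 - 2\epsilon) k A - \sum (\nu_i + n - 2) E_i$ is nef by Step~1, and $\LL - K_X - (1 - \epsilon) k A$ is ample on $X$ for $k \gg 0$.

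Adding these three classes and applying \eqref{kv}, we find that $W$ surjects onto the sections of $\LL$ on all the multiple curves at once. The same then holds for general supports. For $k \gg 0$, sections on $2R$ surject onto sections on any ribbon on $R$. This finishes the proof of (1), and shows that
\[W_Z \to \bigoplus H^0(\LL|_{\nu_i R_i})\]
is surjective for general $R_i \in \RR_\tau$.

Given $K$, take these $R_i$ general with respect to $K$. By Lemma~\ref{corank} and \eqref{many},
\[\dim W_Z - \dim K \geq \big(a_\tau - \rk_\tau(K)\big) \sum M(\nu_i) \geq \frac{\dim W_Z}{1 - \eta} \left(1 - \frac{\rk_\tau(K)}{a_\tau}\right).\]
Thus $\rk_\tau(K) / a_\tau \geq \varphi + \eta(1 - \varphi)$, which implies \eqref{stability}.
\end{proof}

To use this inequality, we need the following form of the stationarity argument (compare \cite{bc}). Put $J = a_1 + \cdots + a_u$, so that $J = O(k)$.

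\begin{lm} \label{stationary}
Let $W' \subseteq W$ be a subspace, and let $s_1, \ldots, s_u \geq 0$. There are an integer $0 \leq j \leq J$ and a subspace $K \subseteq W'$ such that, for a general union $S$ of $s_\tau + j$ members of each $\RR_\tau$ with $\tau \geq 1$,
\[\dim (W' \cap W_S) = \dim K - \sum_\tau (s_\tau + j) \rk_\tau(K).\]
\end{lm}

\begin{proof}
For such a union $S$ and a curve $R \in \RR_\tau$, let $Q(S; R)$ be the image of $W' \cap W_S$ in $H^0(\LL|_R)$. Its dimension for general $(S, R)$ is a nonincreasing function of $j$, with values between $0$ and $a_\tau$. So for some $j \leq J$, these dimensions are the same at $j$ and $j + 1$ for every $\tau$. Fix this $j$.

Adding one general curve to $S$ does not change $Q(S; R)$. Hence neither does replacing one component of $S$ by a general curve of the same family. Replacing the components one at a time, we see that $Q(S; R) = Q(R)$ is independent of $S$ for general $(S, R)$.

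Let $K$ be the sum of the spaces $W' \cap W_S$, as $S$ ranges over a sufficiently small dense open set. Finitely many terms suffice, so $K$ has image $Q(R)$ on a general $R$. For general $S = \bigcup R_i$, we obtain a map
\[K \to \bigoplus_i Q(R_i)\]
with kernel $W' \cap W_S$. It remains to see that it is surjective. Let $S'$ be obtained from $S$ by replacing $R_i$ with a general curve. Then $W' \cap W_{S'}$ lies in $K$, vanishes on the other components of $S$, and maps onto $Q(S'; R_i) = Q(R_i)$.
\end{proof}

From now on, $\theta$ and $\eta$ are as in Proposition~\ref{stable}.

\begin{defi}
A \emph{configuration} $S$ is the union of a scheme $Z$ of weight at most $(\theta k)^{n-1}$ with any number of general members of $\RR_1, \ldots, \RR_u$. Its \emph{weight} is that of $Z$. We put
\[\chi(S) = \dim W - \chi(\LL|_S),\]
which is the expected dimension of $W_S$.
\end{defi}

\begin{cor} \label{approx}
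There is a constant $c_0$ such that the following hold for $k \gg 0$ and every configuration $S$.
\begin{enumerate}
\item If $\chi(S) \geq c_0 k^2$, then $W \to H^0(\LL|_S)$ is surjective.
\item If $\chi(S) \leq -c_0 k^2$, then $W_S = 0$.
\end{enumerate}
Moreover, for every $\delta > 0$ there is $\delta' > 0$ such that, for $k \gg 0$:
\begin{enumerate}
\setcounter{enumi}{2}
\item If $S$ has weight at most $\frac{1}{2}(\theta k)^{n-1}$ and $\chi(S) \leq \delta' k^n$, then no nonzero element of $W_S$ vanishes to order $\lfloor \delta k \rfloor$ along a general member of $\RR_0$.
\end{enumerate}
\end{cor}

\begin{proof}
Choose $c_0$ with $c_0 k^2 \geq J^2$, and let $s_\tau$ be the number of members of $\RR_\tau$ in $S$.

For (1), apply Lemma~\ref{stationary} with $W' = W_Z$. We obtain a configuration $S' \supseteq S$ with $\chi(S') \geq \chi(S) - J^2 \geq 0$. By \eqref{stability},
\[\dim W_{S'} \leq \varphi \Big(\dim W_Z - \sum (s_\tau + j) a_\tau\Big) = \varphi \cdot \chi(S') \leq \chi(S').\]
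So restriction to $S'$ is surjective, and hence so is restriction to $S$.

For (2) and (3), discard the families with $s_\tau < J$. Apply Lemma~\ref{stationary} to the remaining families, with the numbers $s_\tau - J$ and a subspace $W' \subseteq W_Z$. We obtain a configuration $S' \subseteq S$ with $\chi(S') \leq \chi(S) + J^2$, and a number $\varphi \leq \dim W' / \dim W_Z$, such that
\begin{equation} \label{upper}
\dim (W' \cap W_{S'}) \leq \varphi \Big(\chi(S') - \eta (1 - \varphi) \big(\dim W_Z - \chi(S')\big)\Big).
\end{equation}
Taking $W' = W_Z$ proves (2).

For (3), we may decrease $\delta$. So we can assume that $Z' = Z \cup \lfloor \delta k \rfloor R$ has weight at most $(\theta k)^{n-1}$ and, by \eqref{chi}, that $\chi(\LL|_{\lfloor \delta k \rfloor R})$ is at least a positive multiple of $k^n$. Take $W' = W_{Z'}$. By Proposition~\ref{stable}(1), $1 - \varphi$ is bounded below by a positive constant depending on $\delta$. If $\delta'$ is small enough, the right side of \eqref{upper} is then nonpositive for $k \gg 0$.
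\end{proof}

\section{Colliding Rational Curves \label{sec:exact}}

We now use the curves of $\RR_0$ to remove the error term in Corollary~\ref{approx}.

\begin{prop} \label{exact}
For each $k$, let $S$ be a general union of members of $\RR_0, \ldots, \RR_u$, of which $s_0$ are taken from $\RR_0$. Suppose that
\[\chi(S) = o(k^n), \qquad \liminf \frac{s_0}{k^{n-1}} > 0, \qquad s_0 \leq \frac{1}{2} \left(\frac{\theta k}{n}\right)^{n-1}.\]
Then $\dim W_S = \max(\chi(S), 0)$ for $k \gg 0$.
\end{prop}

\begin{proof}
Put $q = \lfloor s_0 / 4 \rfloor$, which has order $k^{n-1}$. If $\chi(S) < -q/2$, delete members of $\RR_1, \ldots, \RR_u$ until $-q/2 \leq \chi(S) \leq 0$. This is possible because each deletion changes $\chi(S)$ by $O(k)$, while deleting all of them makes it positive. It suffices to treat the smaller union, so we assume $\chi(S) \geq -q/2$.

Replace $2q$ of the members of $\RR_0$ by $q$ general ribbons. This gives a configuration $S_0$ with
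\[\chi(S_0) = \chi(S) + q \geq q/2.\]

\emph{Step 1: The map $W \to H^0(\LL|_{S_0})$ is surjective.} At least $2q$ reduced members of $\RR_0$ remain. Since $\ell(\mu) / M(\mu) \to \infty$ and $n \geq 3$, we can fix $\mu \geq 2$, independent of $k$, such that $h = \lfloor 2q / M(\mu) \rfloor$ satisfies $h \cdot \ell(\mu) \geq c_0 k^2$ for $k \gg 0$. For $0 \leq i \leq h$, let $S_i$ be obtained from $S_0$ by replacing $i \cdot M(\mu)$ of these members with $i$ general schemes $\mu R$. Because $(\mu + n - 2)^{n-1} \leq (n-1)^{n-1} M(\mu)$, each $S_i$ has weight at most $n^{n-1} s_0 \leq \frac{1}{2} (\theta k)^{n-1}$. By \eqref{chi},
\[\chi(S_i) = \chi(S_0) + i \cdot \ell(\mu),\]
which is $o(k^n)$ uniformly in $i$.

Restriction to $S_h$ is surjective by Corollary~\ref{approx}(1). Suppose restriction to $S_i$ is surjective, where $i \geq 1$. Write $S_i = S' \cup \mu R$ and $K = W_{S'}$. Then $R$ is general with respect to $K$, the map $K \to H^0(\LL|_{\mu R})$ is surjective, and $\dim K \geq q/2$. Let $j_1$ be as in Lemma~\ref{separate}. Fix $\delta > 0$, independent of $i$ and $k$, such that
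\[j_1 (\delta k)^{n-2} a_0 < q/2 \quad \text{for } k \gg 0.\]
By Corollary~\ref{approx}(3), $K_{\lfloor \delta k \rfloor} = 0$. Lemma~\ref{separate} therefore shows that restriction to $S_{i-1}$ is surjective. The lower bounds on $k$ used here do not depend on $i$, so descending induction completes this step.

\smallskip

\emph{Step 2: Choosing one condition on each ribbon.} Now let $K = W_{S_0}$, which has dimension $\chi(S) + q$. Let $R_1, \ldots, R_q$ be the supports of the ribbons. A point $x \in R_i$ and a normal vector $\xi \in N_x$ define, after trivializing $\LL$ at $x$, a functional
\[\lambda_{x, \xi} \in K^\vee, \qquad F \mapsto dF_x(\xi).\]
For $I \subseteq \{1, \ldots, q\}$, let $\Lambda_I \subseteq K^\vee$ be the span of these functionals over all $i \in I$.

If $I = \{1, \ldots, q\}$, then $\Lambda_I = K^\vee$. Indeed, a section killed by all the functionals vanishes on the configuration obtained by replacing each ribbon with $2R_i$. This replacement lowers $\chi$ by $q\,((n-2) a_0 - O(1))$, which has order $k^n$. So the section is zero by Corollary~\ref{approx}(2).

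Since the ribbons are general in an irreducible family, $\dim \Lambda_I$ depends only on $\# I$. If this dimension fails to increase when one index is added to $I$, then $\Lambda_I$ contains every $\Lambda_{\{i\}}$, and so equals $K^\vee$. It follows that
\[\dim \Lambda_I \geq \min(\# I, \dim K).\]
Rado's theorem \cite{rado} states that finitely many subsets of a vector space have linearly independent representatives, provided that any $i$ of them span a space of dimension at least $i$. Applying it to $\min(q, \dim K)$ of the ribbons, and choosing arbitrarily on the others, we obtain pairs $(x_i, \xi_i)$ such that
\begin{equation} \label{kernel}
\dim \bigcap_{i=1}^q \ker \lambda_{x_i, \xi_i} = \max(\dim K - q, 0) = \max(\chi(S), 0).
\end{equation}

\emph{Step 3: Realizing these conditions by a collision.} Let $v_i \in H^0(N)$ be a nonzero section of the subbundle $\oo_{\pp^1}(1)$ defining the $i$th ribbon, chosen to vanish at $x_i$. Take local coordinates $(z, y)$ centered at $x_i$, with $R_i = \{y = 0\}$. Intersecting with $\{z = 0\}$ defines a submersion from a neighborhood of $R_i$ in $\RR_0$ to $\{z = 0\}$, whose differential kills $v_i$. So there is an arc $R_i(t)$ in $\RR_0$, starting at $R_i$ with tangent vector $v_i$, such that $R_i(t)$ passes through $(0, t^2 \xi_i)$.

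Replace the $i$th ribbon by the pair $R_i, R_i(t)$, for every $i$. Let $W_t$ be the space of sections vanishing on all the resulting curves. By semicontinuity, $\dim W_S \leq \dim W_t$. An element $F$ of $\lim_{t \to 0} W_t$ is the value at $t = 0$ of a holomorphic family $F_t$ that vanishes on both $R_i$ and $R_i(t)$. Comparing these two conditions to first order gives $dF(v_i) = 0$ along $R_i$. So $F$ vanishes on the ribbons, and $F \in K$. Moreover,
\[0 = F_t(0, t^2 \xi_i) - F_t(0, 0) = t^2 \, dF_{x_i}(\xi_i) + O(t^3),\]
so $F$ is killed by every $\lambda_{x_i, \xi_i}$. By \eqref{kernel}, $\dim W_S \leq \max(\chi(S), 0)$. The opposite inequality is automatic.
\end{proof}

\section{Connecting the Curves \label{sec:connect}}

We return to the variety $X \subseteq \pp^r$ of Theorem~\ref{main}. Let $X'$ be the blowup of $X$ at a point $p$, with exceptional divisor $E$.

Let $m$ be a positive integer prime to $n!$. Since $(m+1) \cdots (m+n) \equiv n! \pmod m$, there is an integer $s = s(m) \geq n$ with
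\begin{equation} \label{sm}
\binom{m + n}{n} = ms + 1.
\end{equation}
A general rational curve $T \subset \pp^n$ of degree $s \geq n$ has maximal rank (\cite{hir,be}, or \cite[Theorem~1.2]{mrc}). By \eqref{sm}, all cohomology of $\ii_T(m)$ therefore vanishes. Also $H^1(N_T(-1)) = 0$, since $N_T(-1)$ is globally generated. As in \cite{section}, this means that the hyperplane section of $T$ is a general set of $s$ points.

\begin{prop} \label{connect}
Let $S \subset X'$ be a general union of $s(m)$ curves, taken from families on $X'$ whose members satisfy $E \cdot R = 1$. Then there is a smooth BN-curve $C \subset X$, whose type is the sum of the types of the maps $R \to X$, such that for all $k$ the line bundle $\LL = \oo_{X'}(kH - (m+1)E)$ satisfies
\[h^0(\ii_C(k)) \leq h^0(\ii_S \otimes \LL) \quad \text{and} \quad \chi(\ii_C(k)) = \chi(\ii_S \otimes \LL).\]
\end{prop}

\begin{proof}
Let $\mathcal{X}$ be the blowup of $X \times \mathbb{A}^1$ at $(p, 0)$. Its central fiber is $X_0 = X' \cup P$, where $P \simeq \pp^n$ contains $E$ as a hyperplane. The curve $S$ meets $E$ transversely in $s$ general points. So we can choose $T \subset P$ as above with $T \cap E = S \cap E$. Put $C_0 = S \cup T$.

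Near a node of $C_0$, the total space $\mathcal{X}$ has coordinates $(z_1, z_2, y)$ in which the map to $\mathbb{A}^1$ is $z_1 z_2$, and $C_0 \subset X_0$ is given by $y = 0$. Thus $C_0$ is regularly embedded in $X_0$. Its normal bundle restricts to $N_{T/P}$ on $T$, and to $N_{R/X'}$ on each component $R$ of $S$. Since $H^1(N_{T/P}) = 0$ and $H^1(N_{R/X'}(-E)) = 0$, we have $H^1(N_{C_0/X_0}) = 0$. The relative Hilbert scheme is therefore smooth over $\mathbb{A}^1$ at $C_0$, and $C_0$ deforms to curves $C_t \subset X$. They are connected and of the required type, and the local description shows that they are smooth for small $t \neq 0$.

The pullback of $T_X$ to $C_0$ is trivial on $T$. On each $R$ it contains $T_{X'}|_R$ with finite quotient, so $H^1(T_X|_R(-E)) = 0$. Hence $H^1(T_X|_{C_0}) = 0$, and $C_t$ is a BN-curve.

Finally, the line bundle $\mathcal{M} = \oo_{\mathcal{X}}(kH - (m+1)P)$ restricts to $\LL$ on $X'$, to $\oo_P(m+1)$ on $P$, and to $\oo_X(k)$ on the other fibers. Restriction to $X'$ gives an exact sequence
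\[0 \to \ii_{T/P}(m) \to \ii_{C_0/X_0} \otimes \mathcal{M} \to \ii_{S/X'} \otimes \LL \to 0.\]
The first term has no cohomology. The proposition follows by flatness and semicontinuity, taking $C = C_t$ for very general $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose there are infinitely many exceptional types $v = (\beta, g)$. Passing to a subsequence, we may assume that $d = H \cdot \beta \to \infty$ and $v/d \to \bar{v} = (\bar{\beta}, \bar{g}) \in \BB^\circ$, with $\bar{\beta}$ admissible and $H \cdot \bar{\beta} = 1$. We will construct a curve of maximal rank for all large $d$ in this sequence.

\smallskip

\emph{The families.} Choose $\delta$ as in Lemma~\ref{types}. After decreasing $\delta$, there is $\kappa > 0$ such that every $\beta'$ within $\delta$ of $\bar{\beta}$ satisfies $H \cdot \beta' \geq 1/2$ and
\begin{equation} \label{margin}
(Y \cdot \beta') H^n \leq (1 - \kappa) \, n (Y \cdot H^{n-1})(H \cdot \beta') \quad \text{for all effective } Y.
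\end{equation}
Let $\sigma \in (0, \delta/2]$ be small, and put $\epsilon = (\sigma H^n)^{1/(n-1)}$. Let $v_\tau = (\beta_\tau, g_\tau)$, for $1 \leq \tau \leq u$, be the lattice points with $g_\tau \geq 0$ and $|\sigma v_\tau - \bar{v}| \leq \delta$. Each is the type of a $3$-free embedded curve. Let $v_0$ be the type of a $3$-free embedded rational curve.

Choose $p \in X$ general, so that a $3$-free embedded curve of each of these types passes through $p$. Since $T_X(-E) \subset T_{X'}$, their proper transforms are $2$-free. They determine families $\RR_0, \ldots, \RR_u$ on $X'$ with $E \cdot R = 1$. The class $A = H - \epsilon E$ is ample once $\epsilon < 1$.

We check that $R \in \RR_\tau$ is admissible for $A$ when $\tau \geq 1$ and $\sigma$ is small. We have $A^n \leq H^n$, and
\[A \cdot R \geq (1 - 2\sigma\epsilon)(H \cdot \beta_\tau) \geq \frac{1 - 2\sigma\epsilon}{2\sigma}.\]
For the exceptional divisor, $(E \cdot R) A^n \leq H^n$, whereas
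\[n (E \cdot A^{n-1})(A \cdot R) = n \sigma H^n (A \cdot R) \geq \tfrac{3}{2} (1 - 2\sigma\epsilon) H^n.\]
For the proper transform $Y'$ of a prime divisor $Y$, we have $0 \leq Y' \cdot R \leq Y \cdot \beta_\tau$. Since $\mult_p(Y) \leq Y \cdot H^{n-1}$, we also have
\[Y' \cdot A^{n-1} \geq (1 - \epsilon^{n-1}) \, Y \cdot H^{n-1}.\]
Together with \eqref{margin}, these estimates show that the ratio of the two sides of \eqref{adm} is bounded by a constant less than $1$ for all prime divisors on $X'$. The required smallness of $\sigma$ depends only on $\kappa$, $n$ and $H^n$. We fix such a $\sigma$, and let $\theta$ be given by Proposition~\ref{stable} for $A$ and these families.

\smallskip

\emph{The decomposition of $v$.} Let $k_0$ be the largest integer $k$ for which
\[\chi(k) := \chi(\oo_X(k)) - (kd + 1 - g) \leq 0.\]
Since $g = O(d)$, we have $k_0^{n-1} \sim n!\, d / H^n$, and both $\chi(k_0)$ and $\chi(k_0 + 1)$ are $O(k_0^{n-1})$.

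We have $s(m) \sim m^{n-1}/n!$, and the integers prime to $n!$ have bounded gaps. So we may choose $m$, depending on $d$, with $s = s(m) \sim \sigma d$. Then $m / k_0 \to \epsilon$. For $k = k_0$ or $k_0 + 1$, the bundles $\LL = \oo_{X'}(kH - (m+1)E)$ therefore satisfy $\LL / k \to A$.

Put $s_0 = \lfloor \theta' d \rfloor$. Here $\theta' \in (0, \sigma)$ is a constant so small that $s_0 \leq \frac{1}{2} (\theta k_0 / n)^{n-1}$ for large $d$, and that
\[\left| \sigma \cdot \frac{\bar{v} - \theta' v_0}{\sigma - \theta'} - \bar{v} \right| < \frac{\delta}{2}.\]
By rounding each coordinate up or down, we can write $v - s_0 v_0$ as a sum of $s - s_0$ lattice points, each within distance $1$ of $(v - s_0 v_0)/(s - s_0)$ and with nonnegative genus. For large $d$, all of them are among $v_1, \ldots, v_u$.

Let $S \subset X'$ be the corresponding general union of $s$ curves, $s_0$ of which come from $\RR_0$. Let $C$ be the BN-curve of type $v$ given by Proposition~\ref{connect}.

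\smallskip

\emph{The Hilbert function.} For $k = k_0$ and $k = k_0 + 1$, Proposition~\ref{connect} gives $\chi(S) = \chi(k)$. So Proposition~\ref{exact} applies, and for large $d$ we obtain
\[H^0(\ii_C(k_0)) = 0 \quad \text{and} \quad h^0(\ii_C(k_0 + 1)) \leq \chi(k_0 + 1).\]
The first statement gives injectivity of the restriction map for all $k \leq k_0$. For $k \geq k_0 - n$, the higher cohomology of $\oo_X(k)$ and $\oo_C(k)$ vanishes. Hence the second statement gives $H^1(\ii_C(k_0 + 1)) = 0$, and $H^i(\ii_C(k_0 + 2 - i)) = 0$ for all $i \geq 2$ as well. Thus the ideal sheaf of $C$ in $X$ is $(k_0 + 2)$-regular, and the restriction map is surjective for all $k \geq k_0 + 1$.

So $C$ has maximal rank, contradicting the choice of $v$. The final assertion of the theorem follows because these vanishings are open conditions, and $H^1(T_X|_C) = 0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{fano}]
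Let $Y$ be a nonzero pseudoeffective class, which is nef by assumption. By Siu's inequality \cite[2.2.15]{laz}, the class
\[D = n (Y \cdot H^{n-1}) H - (H^n) Y\]
is pseudoeffective, and so is nonnegative on the class of any free map. If $(\beta, g) \in \BB^\circ$, then $(\beta - t H^{n-1}, g) \in \BB$ for small $t > 0$. Therefore
\[D \cdot \beta \geq t \, D \cdot H^{n-1} = t (n - 1) (Y \cdot H^{n-1}) H^n > 0,\]
and $\beta$ is admissible.
\end{proof}

\section{The Converse \label{sec:converse}}

It remains to show that when \eqref{adm} is reversed, the section of the curve by a divisor has too many points to impose independent conditions.

\begin{proof}[Proof of Theorem~\ref{converse}]
Suppose that infinitely many of these types $(\beta, g)$ are represented by smooth curves $C$ of maximal rank. As before, we may assume that $d \to \infty$ and that $(\beta, g)/d$ converges to a point $(\bar{\beta}, \bar{g})$ of $\rr_{>0} \cdot \Omega$. Since \eqref{adm} is linear in $Y$, there is a prime divisor $Y$ with
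\begin{equation} \label{reverse}
(Y \cdot \bar{\beta}) H^n > n (Y \cdot H^{n-1}).
\end{equation}
Let $k = k_0 + 1$, with $k_0$ as in the previous section. For large $d$ we have $h^0(\oo_X(k)) > h^0(\oo_C(k))$, so restriction to $C$ must be surjective in degree $k$.

If $C \not\subset Y$, then $kd - Y \cdot \beta > 2g - 2$ for large $d$. So $H^0(\oo_C(k))$, and hence $H^0(\oo_X(k))$, surjects onto $H^0(\oo_{C \cap Y}(k))$. The latter map factors through $H^0(\oo_Y(k))$, which gives
\[Y \cdot \beta \leq h^0(\oo_Y(k)).\]
If $C \subset Y$, the same inequality holds, because then $h^0(\oo_Y(k)) \geq kd + 1 - g$ while $Y \cdot \beta = O(d)$. But
\[h^0(\oo_Y(k)) \sim \frac{k^{n-1} (Y \cdot H^{n-1})}{(n-1)!} \sim \frac{n d \, (Y \cdot H^{n-1})}{H^n}.\]
Dividing by $d$ and passing to the limit contradicts \eqref{reverse}.
\end{proof}

\end{document}
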